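\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{notn}{Notation}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sn}{\mathbb{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ep}{\varepsilon}
\newcommand{\les}{\lessapprox}
\newcommand{\ges}{\gtrapprox}
\newcommand{\GG}{\Gamma\backslash G}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Rate of evolution of curves under geodesic flow]{Rate of evolution of
smooth curves under geodesic flow on arbitrary hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shah proved that a smooth curve in general position in the unit tangent bundle
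of a finite volume hyperbolic manifold equidistributes under the geodesic flow.
For nondegenerate curves we show that the convergence is exponentially fast, with
an exponent depending only on the dimension, the order of nondegeneracy and the
spectral gap. We also remove the assumption of finite volume. On every complete
hyperbolic manifold the averages along the evolved curve are H\"older continuous
in the position of the curve, uniformly in time, with an exponent independent of
the manifold. This yields a local limit theorem for curves on abelian covers.

The proof is an entropy argument and does not use Ratner's theorems.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=\Gamma\backslash\HH^n$ be a complete orientable hyperbolic manifold with
$n\ge3$, and let $\{g_t\}$ be the geodesic flow on $T^1(M)$. Let $I=[0,1]$ and let
$\psi:I\to T^1(M)$ be a Lipschitz map. Lift $\psi$ to $T^1(\HH^n)$, and let
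$\sigma:I\to\Sn^{n-1}\subset\R^n$ be the curve of forward endpoints of the lift.

Suppose that $M$ has finite volume, and let $\mu$ be the Liouville probability
measure. Shah \cite[Theorem~1.1]{S2} proved that $g_t\psi$ equidistributes with
respect to $\mu$ under three conditions: $\sigma$ is of class $C^n$,
$\sigma'\neq0$ almost everywhere, and $\sigma$ spends no time in the boundary
of any lift of a proper closed totally geodesic submanifold. His proof rests on
Ratner's measure classification and gives no rate.

We call $\sigma$ \emph{$l$-nondegenerate} if it is of class $C^{l+1}$ and
$\sigma'(s),\dots,\sigma^{(l)}(s)$ span $\R^n$ for every $s$. An analytic curve
which lies in no hypersphere is $l$-nondegenerate for some $l$. Let $\lambda_1(M)$
be the bottom of the Laplace spectrum on functions of mean zero, and let
$\|f\|_{\rm Lip}$ be the sum of the supremum norm and the Lipschitz constant.

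\begin{theo}\label{thm:rate}
Suppose that $M$ has finite volume and $\sigma$ is $l$-nondegenerate. Then there
is $C>0$ such that for all bounded Lipschitz $f$ and all $t\ge0$,
\begin{equation}\label{eq:rate}
\Bigl|\int_I f(g_t\psi(s))\,ds-\int_{T^1(M)} f\,d\mu\Bigr|
\le Ce^{-\kappa t}\|f\|_{\rm Lip}.
\end{equation}
Here $\kappa=c\min\{1,\lambda_1(M)\}$, and $c>0$ depends only on $n$ and $l$.
\end{theo}

If the exponent may depend on $M$ in an arbitrary way, much less is needed. For a
curve $\sigma$ in $\Sn^{n-1}$ or $\R^{n-1}$ put
\[
\Theta_\sigma(\varrho)=\sup_S|\{s\in I:\dist(\sigma(s),S)\le\varrho\}|,
\]
where $S$ runs over all hyperspheres. Throughout, affine subspaces count as
spheres. By the sublevel set lemma of van der Corput, an $l$-nondegenerate curve
satisfies $\Theta_\sigma(\varrho)=O(\varrho^{1/l})$.

\begin{theo}\label{thm:C2}
Suppose that $M$ has finite volume.
\begin{enumerate}
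\item[a)] If $\sigma$ is a $C^2$ immersion and
$\Theta_\sigma(\varrho)=O(\varrho^\beta)$ for some $\beta>0$, then \eqref{eq:rate}
holds for some $C,\kappa>0$.
\item[b)] If \eqref{eq:rate} holds for some $C,\kappa>0$, and $S$ bounds a lift
of a compact totally geodesic hypersurface of $M$, then
$|\{s:\dist(\sigma(s),S)\le\varrho\}|=O(\varrho^\beta)$ for some $\beta>0$.
\end{enumerate}
\end{theo}

A $C^\infty$ curve which is not $l$-nondegenerate for any $l$ has contact of
infinite order with some hypersphere. By b), a M\"obius image of it violates
\eqref{eq:rate} in any $M$ containing a compact totally geodesic hypersurface.
So among $C^\infty$ curves, nondegeneracy is exactly the condition for an
exponential rate in every position and in every manifold of finite volume.

\subsection{Evolution of curves on abelian covers}
Let $M$ be a regular cover of a closed hyperbolic manifold with deck group
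$\mathbb Z^q$, and let $dx$ be the Liouville measure. Oh and Pan \cite{OP} proved
that there is $c_M>0$ such that
\begin{equation}\label{eq:OP}
\lim_{t\to\infty}t^{q/2}\int f_1(g_tx)f_2(x)\,dx=c_M\int f_1\,dx\int f_2\,dx
\end{equation}
for all $f_1,f_2\in C_c(T^1(M))$. The same law holds along a curve.

\begin{theo}\label{thm:abelian}
If $M$ is such a cover and $\sigma$ is $l$-nondegenerate, then
\[
\lim_{t\to\infty}t^{q/2}\int_I f(g_t\psi(s))\,ds=c_M\int f\,dx,
\qquad\forall f\in C_c(T^1(M)).
\]
\end{theo}

\subsection{Flows on quotients by arbitrary discrete groups}
Put $d=n-1$. Let $G\cong\SO(n,1)^\circ$ be the group of orientation preserving
M\"obius transformations of $\R^d\cup\{\infty\}$. It acts on the upper half space
$\HH^n$, with base point $o=(0,1)$. Let $u(y)$ be the translation by $y\in\R^d$,
and let $a_t$ be multiplication by $e^{-t}$. Then $T^1(M)=\GG/\SO(d)$, the geodesic
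flow is right multiplication by $a_t$, and the forward endpoint of $g$ is $g(0)$.

For a $C^2$ function $f$ on $\GG$, let $\partial_jf$ be its derivative along
$x\mapsto xu(\lambda e_j)$. Complete the $\partial_j$ to a basis of the Lie
algebra $\mathfrak g$. Let $\|f\|$ be the sum of the $L^\infty$ and $L^2$ norms of
the derivatives of $f$ of order at most two, for a fixed Haar measure on $G$.

Fix real numbers $K\ge2$ and $0<\beta\le1$. We consider discrete subgroups
$\Gamma<G$ and curves $\phi:I\to\R^d$ such that, for some $L\ge2$,
\begin{equation}\label{eq:hyp}
\begin{gathered}
\|\phi\|_{C^K}\le L,\qquad
\Theta_\phi(\varrho)\le L\varrho^\beta\quad\forall\varrho>0,\\
\#\{\gamma\in\Gamma:\dist(\gamma o,o)\le1\}\le L.
\end{gathered}
\end{equation}
If $K$ is not an integer, $C^K$ is the H\"older class. Our main result is the
following.

\begin{theo}\label{thm:main}
Suppose that $\beta K>1$. There are $\kappa,C>0$, depending only on $n,K,\beta$,
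such that for every discrete subgroup $\Gamma<G$ and every $\phi$ satisfying
\eqref{eq:hyp},
\[
\Bigl|\int_I f(\Gamma u(\phi(s)+y)a_t)\,ds-\int_I f(\Gamma u(\phi(s))a_t)\,ds\Bigr|
\le L^C|y|^\kappa\|f\|
\]
for all $f$, all $t\ge0$ and all $y\in\R^d$ with $|y|\le1$.
\end{theo}

Averaging over $y$, one may therefore replace the curve by a thin tube in its
horosphere, with an error that is uniform in time. For an $l$-nondegenerate curve
one takes $K=l+1$ and $\beta=1/l$. We do not compute $\kappa$, and we do not decide
whether the condition $\beta K>1$ can be relaxed. We also say nothing about those
curves in Shah's theorem for which $\Theta_\sigma$ has no power decay.

Analytic curves were first treated in \cite{S1}; see \cite{PY,Shin} for qualitative
extensions to other groups. The closest effective result is that of
Lindenstrauss, Mohammadi and Wang \cite{LMW}. It concerns translates of straight
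segments when $n=3$ and $\Gamma$ is a lattice. It uses arithmeticity or algebraic
entries, and its exponents depend on $\Gamma$. For $n=3$ one should expect
Theorem~\ref{thm:C2}\,a) to follow from it by approximating the curve by tangent
lines. Effective theorems for $\mathrm{SL}_3(\R)$, with applications to curves, and
for products of $\mathrm{SL}_2$ are in \cite{LYang,LMY}.

As in \cite{BFLM,LM,LMW}, we show that the evolved measure has large dimension
and conclude with an $L^2$ estimate. In \S\ref{sec:mono} we show that the dimension
is nondecreasing in time. This uses a subcritical projection inequality of the kind
found in the multislicing method of B\'enard and He \cite{BH}, and a comparison of
forward and backward entropy in the spirit of \cite{LY}. In \S\ref{sec:int} a
classical Fourier argument for projections (cf.\ \cite{Ob}) shows that the
entropy rate is an integer $k$. If $k<d$, then the magnified pieces of the curve lie
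near a single $k$-sphere modulo $\Gamma$.

The new step, which replaces the closing lemma, is
Proposition~\ref{prop:improve}. Since the curve is smooth, its displacement from
this sphere is nearly polynomial in each affine chart that puts a backward
endpoint at infinity. There are many backward endpoints, and a displacement that
is polynomial in two such charts is that of another sphere. Hence the
approximation improves as we go back in time, until it contradicts the bound on
$\Theta_\phi$.

\section{Large sets and entropy}

All the results will be deduced from the following estimate.

\begin{theo}\label{thm:key}
Assume \eqref{eq:hyp} and one of the following.
\begin{enumerate}
\item[(I)] $\beta K>1$.
\item[(II)] $\Gamma$ is a fixed lattice, $K=2$, and $|\phi'|\ge1/L$.
\end{enumerate}
There is $\kappa>0$, depending only on $n,K,\beta$, and in case {\rm(II)} also on
$\Gamma$, such that
\[
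\Bigl|\int_I\partial_jf(\Gamma u(\phi(s))a_T)\,ds\Bigr|
\le L^{1/\kappa}e^{-\kappa T}\|f\|,\qquad\forall\,T\ge0,\ 1\le j\le d.
\]
\end{theo}

Until the end of \S\ref{sec:spheres} we suppose that this is false. Letting
$\kappa\to0$, we get a sequence of data $(\Gamma,\phi,L,f,T)$, with $f$ real and
$\|f\|=1$, such that $T\to\infty$, $L=e^{o(T)}$, and
\begin{equation}\label{eq:bad}
\eta:=\int_I\partial_jf(\Gamma u(\phi(s))a_T)\,ds\ge e^{-o(T)}.
\end{equation}

\begin{notn}
We suppress the index of the sequence, and take all limits along a fixed
nonprincipal ultrafilter. Put $\ep=e^{-T}$. We write $X\les Y$, or $X=O^*(Y)$, if
$|X|\le\ep^{-o(1)}Y$ uniformly in the variables present. We write $X\approx Y$ if
$X\les Y\les X$. A quantity is \emph{moderate} if it is $\les1$, and a M\"obius map
is moderate if its matrix norm is. A subset of a Euclidean space is \emph{large}
if its measure is $\ges1$.

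From now on times $t\in(0,1]$ are measured in units of $T$. Times and exponents of
$\ep$ are rational and independent of $T$, and Lipschitz functions of them are
extended by continuity. A bound valid with a loss $\ep^{-\rho}$ for each $\rho>0$
holds with $\les$, as one sees by letting $\rho\to0$ slowly.
\end{notn}

We often use the Remez inequality: if a polynomial of bounded degree is
$O^*(\ep^r)$ on a large subset of a ball of moderate radius about the origin, then
its coefficients are $O^*(\ep^r)$.

A \emph{variable} is a random variable $V$ with at most $e^{O(T)}$ values. Let
$H(V)$ be the limit of its Shannon entropy divided by $T$, and define $H(V|V')$
similarly. We say that $V$ \emph{determines} $V'$ if each value of $V$ is
compatible with $\les1$ values of $V'$; then $H(V'|V)=0$. Two variables are
\emph{equivalent} if each determines the other. For a point $x$ of a metric space,
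$[x]_r$ denotes a nearest point to $x$ in a fixed maximal $\ep^r$-separated set.

Unless stated otherwise, a variable is a function of $s$, which is chosen uniformly
in a large set $\Omega\subset I$. We call $\Omega$ \emph{regular} for $V$ if $V$
takes $\les\ep^{-H(V)}$ values on $\Omega$, each on a set of measure
$\les\ep^{H(V)}$. Then every large subset of $\Omega$ is regular for $V$,
\emph{with the same value of} $H(V)$.

\begin{lem}\label{lem:reg}
{\rm(i)} Every large set has a large subset which is regular for each of countably
many given variables.

{\rm(ii)} Let $\Omega$ be regular for finitely many variables $V$. After removing a
set of measure $o(|\Omega|)$, every nonempty level set of each $V$ has measure
$\approx\ep^{H(V)}$. If $V$ and $(V,V')$ are among these variables, each value of
$V$ is then compatible with $\approx\ep^{-H(V'|V)}$ values of $V'$.
\end{lem}

\begin{proof}
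For one variable, discard the level sets of measure less than $\ep^C$, with $C$ a
large constant. Sort the others into $O(T)$ classes by the dyadic size of their
measure, and keep the heaviest class. For countably many variables, do this for a
slowly growing number of them. This proves (i). For (ii), repeatedly delete any level set of any $V$ whose
current measure is less than $|\Omega|/(T\,\#V(\Omega))$, this threshold being
computed from the original set.
\end{proof}

To \emph{shrink} $\Omega$ is to replace it by a large subset. Whenever we introduce
variables, we tacitly shrink $\Omega$ so that it is regular for all finite tuples of
the variables introduced so far. Thus later shrinking never changes an entropy.

A \emph{$t$-interval} is an interval $[i\ep^t,(i+1)\ep^t)$ with $i\in\mathbb Z$.
Given $t$ and $\lambda\in[-1,1]$, let $\Omega_\lambda$ be the set of $s\in\Omega$
such that $s+\lambda\ep^t$ lies in $\Omega$ and in the same $t$-interval as $s$.

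\begin{lem}\label{lem:rec}
The set $\Omega_\lambda$ is large for all $\lambda$ in a large set. There are
$\lambda_1=0,\lambda_2,\lambda_3$, at mutual distances $\ges1$, such that
$\Omega_{\lambda_2}\cap\Omega_{\lambda_3}$ is large.
\end{lem}

\begin{proof}
Summing over the $t$-intervals $J$, we have
\[
\int_{-1}^1|\Omega_\lambda|\,d\lambda=\ep^{-t}\sum_J|\Omega\cap J|^2\ge|\Omega|^2/2.
\]
This gives the first claim. Applying it again to $\Omega_{\lambda_2}$ gives the second.
\end{proof}

By regularity, $V(s+\lambda\ep^t)$ has entropy $H(V)$ on any large subset of
$\Omega_\lambda$.

\subsection{Choice of the set and of the frames}
Let $\Omega$ be the set of $s$ such that the integrand of \eqref{eq:bad} has
average at least $\eta/2$ on every dyadic interval containing $s$. The complement
is a disjoint union of intervals on which the average is less than $\eta/2$.
Hence $|\Omega|\ge\eta/2$, and $\Omega$ is large.

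We may shrink $\Omega$ so that $|\phi'|\ges1$ on it. In case (II) this is assumed.
In case (I), suppose that $\{|\phi'|\le\ep^{cK}\}$ is large for some $c>0$. Then it
fills a proportion $\ges1$ of an interval $J$ of length $\ep^c$. By Taylor's formula
and the Remez inequality, $|\phi'|\les\ep^{c(K-1)}$ on $J$. So $\phi(J)$ has diameter
$\les\ep^{cK}$, and \eqref{eq:hyp} gives $\ep^c\les\ep^{cK\beta}$, which is false.

\begin{notn}
Let $Z\cong\SO(d-1)$ be the group of rotations fixing $e_1$. It commutes with
$w_\lambda=u(\lambda e_1)$ and $\hat a_\tau=a_{\tau T}$, so these act on $G/Z$ on
the right. We give $G/Z$ a $G$-invariant Riemannian metric. Its dimension is $3d$,
and $\hat a_\tau$ distorts distances by a factor $O(\ep^{-|\tau|})$.

As in \cite{S1,S2}, we align the frames with the curve. For $s\in\Omega$ choose a
linear similarity $\ell(s)\in G$ with $\ell(s)e_1=\phi'(s)$; it is moderate. Put
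\[
\omega_t(s)=u(\phi(s))\ell(s)\hat a_t,\qquad x_t(s)=\Gamma\omega_t(s)Z,\qquad
h(t,r)=H([x_t]_r).
\]
\end{notn}

We have $\omega_{t+\tau}=\omega_t\hat a_\tau$, so $h$ is Lipschitz in $(t,r)$ by a
packing argument. For $s\in\Omega_\lambda$, Taylor's formula gives
\begin{equation}\label{eq:tangent}
\dist\bigl(\omega_t(s+\lambda\ep^t)Z,\ \omega_t(s)w_\lambda Z\bigr)\les\ep^t .
\end{equation}

\section{Linear dynamics and monotonicity of entropy}\label{sec:mono}

\begin{lem}\label{lem:local}
Let $\xi$ be a random point of $G/Z$ such that $[\xi]_0$ has $e^{O(T)}$ values. Let
$\lambda_1,\lambda_2,\lambda_3\in[-1,1]$ be at mutual distances $\ges1$, and put
$\xi_i=\xi w_{\lambda_i}\hat a_\tau$. Then
\begin{align}
\textstyle\sum_iH([\xi_i]_r\,|\,[\xi]_r)&\ge H([\xi]_{r+\tau})-H([\xi]_r)
&&(0<\tau<r),\label{eq:La}\\
\textstyle\sum_iH([\xi]_r\,|\,[\xi_i]_r)&\le H([\xi]_r)-H([\xi]_{r-\tau})
&&(0<2\tau<r).\label{eq:Lb}
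\end{align}
Consequently, for $0<2\tau<r$,
\begin{equation}\label{eq:Lc}
\textstyle\sum_iH([\xi_i]_r)\ge H([\xi]_{r-\tau})+H([\xi]_r)+H([\xi]_{r+\tau}).
\end{equation}
\end{lem}

\begin{proof}
Restrict conformal vector fields to the line $\R e_1$. This identifies the Killing
complement of $\mathrm{Lie}(Z)$ in $\mathfrak g$ with the space of polynomials
$q:\R\to\R^d$ of degree at most two. The operator $\Ad(w_\lambda\hat a_\tau)^{-1}$
sends $q$ to $\ep^{-\tau}q(\lambda+\ep^\tau\,\cdot\,)$.

Condition on $[\xi]_\rho$, where $\rho>\tau$. Then $\xi=g\exp(q)Z$ with $g$ fixed and
$|q|=O(\ep^\rho)$. Both $q$ and its images lie in a region where the exponential
chart is bi-Lipschitz. So $[\xi_i]_r$ is equivalent to
\[
\bigl([q(\lambda_i)]_{r+\tau},\ [q'(\lambda_i)]_r,\ [q'']_{r-\tau}\bigr).
\]
With $\rho=r$ we get \eqref{eq:La}, because the three values $q(\lambda_i)$ determine
$q$.

For \eqref{eq:Lb} take $\rho=r-\tau$, and note that $[\xi_i]_r$ determines
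$[\xi]_\rho$. Write $q=\sum_jb_j(\,\cdot-\lambda_j)^2$ with $b_j\in\R^d$. Then
$[\xi_i]_r$ determines $[b_j]_r$ for $j\ne i$. Hence
\[
H([\xi]_r\,|\,[\xi_i]_r)\le H\bigl([b_i]_r\,\big|\,[\xi]_\rho,([b_j]_r)_{j<i}\bigr),
\]
and we sum by the chain rule. Subtracting \eqref{eq:Lb} from \eqref{eq:La} gives
\eqref{eq:Lc}.
\end{proof}

\begin{lem}\label{lem:calc}
Let $F(t,r)$ be Lipschitz, and suppose that for $0<2\tau<r\le t-\tau$,
\[
3F(t+\tau,r)\ge F(t,r-\tau)+F(t,r)+F(t,r+\tau).
\]
Then $\int_0^RF(t,r)\,dr$ is nondecreasing in $t\in[R,1]$.
\end{lem}

\begin{proof}
Let $t\ge R+\tau$. The second difference of $F(t,\cdot)$ with step $\tau$ has integral
$O(\tau^2)$ over $[2\tau,R]$. The integral of $F(t+\tau,\cdot)-F(t,\cdot)$ over
$[0,2\tau]$ is also $O(\tau^2)$. So a time step $\tau$ lowers $\int_0^RF$ by at most
$O(\tau^2)$. Sum over the steps and let $\tau\to0$.
\end{proof}

\begin{prop}[Nondivergence]\label{prop:nondiv}
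After shrinking $\Omega$, for each $t$ and all $s\in\Omega$ there are $\les1$
elements of $\Gamma$ which move $\omega_t(s)Z$ by at most $1$.
\end{prop}

\begin{proof}
By pigeonholing, we may assume that for all $s\in\Omega$ the number of elements
moving $\omega_t(s)Z$ by at most $\ep^r$ is $\approx\ep^{-N(t,r)}$. Covering larger
balls by smaller ones shows that $N$ is Lipschitz. Together with \eqref{eq:hyp}, it
also shows that $0\le N(t,r)=O(t)$.

Let $2\tau<r\le t-\tau$. Take the $\lambda_i$ of Lemma~\ref{lem:rec}, fix
$s\in\Omega_{\lambda_2}\cap\Omega_{\lambda_3}$, and put $z=\omega_t(s)Z$. Let
$\Gamma_c=\{\gamma:\dist(\gamma z,z)\le c\}$, and let $\xi=\gamma z$ with $\gamma$
uniform in $\Gamma_1$. A ball of radius $\ep^\rho$ contains $\gamma z$ for
$\les\ep^{-N(t,\rho)}$ elements $\gamma$. So
\[
H([\xi]_\rho)\ge N(t,0)-N(t,\rho).
\]

Put $z_i=zw_{\lambda_i}\hat a_\tau$, and let $D_i\subset\Gamma_1$ be the set of
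elements moving $z_i$ by at most $\ep^r$. By \eqref{eq:tangent},
$\#D_i\approx\ep^{-N(t+\tau,r)}$. If some of the points $\gamma z_i$ are
$3\ep^r$-separated, the corresponding sets $\gamma D_i\subset\Gamma_2$ are disjoint.
Since $\#\Gamma_2=O(\#\Gamma_1)$,
\[
H([\xi_i]_r)\le N(t,0)-N(t+\tau,r).
\]
By \eqref{eq:Lc}, Lemma~\ref{lem:calc} applies to $-N$. Thus
$\int_0^RN(t,r)\,dr\le\int_0^RN(R,r)\,dr=O(R^2)$. Dividing by $R$ and letting $R\to0$
gives $N(t,0)=0$.
\end{proof}

\begin{prop}\label{prop:mono}
For $r+\tau\le t$ we have
\begin{align}
3H([x_{t+\tau}]_r\,|\,[x_t]_r)&\ge h(t,r+\tau)-h(t,r)&&(\tau\le r),\label{eq:fwd}\\
3H([x_t]_r\,|\,[x_{t+\tau}]_r)&\le h(t,r)-h(t,r-\tau)&&(2\tau\le r).\label{eq:bwd}
\end{align}
The integral $\int_0^Rh(t,r)\,dr$ is nondecreasing in $t\in[R,1]$. Moreover
$h(t,0)=0$, and hence $h(t,r)\le3dr$.
\end{prop}

\begin{proof}
Fix a lift to $G/Z$ of each value of $[x_t]_0$, and let $\xi(s)$ be a lift of
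$x_t(s)$ within distance $1$ of it. By Proposition~\ref{prop:nondiv}, $[\xi]_\rho$ is
equivalent to $[x_t]_\rho$. Apply Lemma~\ref{lem:local} on
$\Omega_{\lambda_2}\cap\Omega_{\lambda_3}$.

By \eqref{eq:tangent}, $[\xi_i]_r$ determines $[x_{t+\tau}(s+\lambda_i\ep^t)]_r$.
Conversely, the latter determines $[x_t(s)]_0$, which leaves $\les1$ choices for the
lift $\xi_i$. So these two variables are equivalent. By regularity, the shift of $s$
changes no entropy. This gives \eqref{eq:fwd} and \eqref{eq:bwd}, the endpoint cases
following by continuity. Lemma~\ref{lem:calc} then gives the monotonicity.

For $s\in\Omega$ we have $\partial_jf\ge\eta/2$ at $\Gamma u(\phi(s))a_T$. So
$\partial_jf\ge\eta/4$ on a ball of radius $\ges1$ about this point, and the ball has
measure $\ges1$ by Proposition~\ref{prop:nondiv}. As $\|\partial_jf\|_2\le1$, a disjoint
family of such balls has $\les1$ members. Thus $h(1,0)=0$. By monotonicity
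$\int_0^Rh(t,r)\,dr=O(R^2)$, and so $h(t,0)=0$.
\end{proof}

\subsection{Charts and itineraries}
Let $\iota(y)=y/|y|^2$ and $u^-(v)=\iota u(v)\iota$. Fix a small neighbourhood
$\mathcal O$ of the identity in $G$. Since $h(t,0)=0$, we may shrink $\Omega$ so that
for each $t$ there is $o_t\in G$ with $\omega_t(\Omega)\subset\Gamma o_t\mathcal O$.
For each $t$-interval meeting $\Omega$, choose $p_t\in\Gamma o_t$ such that
$p_t^{-1}\omega_t(s)\in\mathcal O$ for one $s\in\Omega$ in that interval. Write
\[
\xi_t=p_t^{-1}\omega_t=u^-(v_t)u(A_t)\ell_t,\qquad B_t=\ell_te_1,\qquad
y_t=\xi_t(0)=p_t^{-1}(\phi(s)),
\]
where $\ell_t$ is a linear similarity. Thus $y_t=u^-(v_t)(A_t)$ is the forward
endpoint in the chart, and $\iota(v_t)$ is the backward endpoint.

By \eqref{eq:tangent} we have $|v_t|\le1/100$, $|B_t-e_1|\le1/100$, $|A_t|\le2$ and
$|y_t|\le3$. The triple $(v,A,B)$ is a coordinate system on $G/Z$, so $[x_t]_r$ is
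equivalent to $[v_t,A_t,B_t]_r$. For $s\in\Omega_\lambda$,
\begin{equation}\label{eq:shear}
(v_t,A_t,B_t)(s+\lambda\ep^t)=(v_t,A_t+\lambda B_t,B_t)(s)+O^*(\ep^t).
\end{equation}

For $t\le t'$ put
\[
p_{t,t'}=p_t^{-1}p_{t'}=\xi_t\hat a_{t'-t}\xi_{t'}^{-1},\qquad E(t,t')=H(p_{t,t'}).
\]
The points $p_{t,t'}o$ and $\iota p_{t,t'}^{-1}o$ of $\HH^n$ are at bounded distance
from $(y_t,\ep^{t'-t})$ and $(v_{t'},\ep^{t'-t})$ respectively. By
Proposition~\ref{prop:nondiv}, it follows that
\begin{equation}\label{eq:blocks}
p_{t,t'},\quad [y_t]_{t'-t}\quad\text{and}\quad[v_{t'}]_{t'-t}\quad\text{are equivalent}.
\end{equation}
Since $p_{t,t+r}=p_{t,t+\rho}p_{t+\rho,t+r}$, we obtain for $\rho\le r$:
\begin{equation}\label{eq:branch}
\text{a ball of radius $\ep^\rho$ contains $\les\ep^{-E(t+\rho,t+r)}$ values of $[y_t]_r$.}
\end{equation}
For a fixed value of $[v_t]_r$ the same is true of $[A_t]_r$. By \eqref{eq:shear} it is
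also true of $[A_t+\lambda B_t]_r$ on $\Omega_\lambda$. Taking $\lambda=\lambda_2$, we get
\begin{equation}\label{eq:two}
H([v_t]_r,[A_t,B_t]_\rho)\ge h(t,r)-2E(t+\rho,t+r)\qquad(0\le\rho\le r<t).
\end{equation}
In particular,
\begin{equation}\label{eq:upper}
h(t,r)\le E(t-r,t)+2E(t,t+r).
\end{equation}
The next lemma is a converse on average.

\begin{lem}\label{lem:lower}
If $0<2r<a<b\le1$, then $\int_a^bh(t,r)\,dt\ge3rE(a,b)-O(r^2)$.
\end{lem}

\begin{proof}
Divide $[a,b]$ by points $t_j$ with step $\tau$, and let $2\tau\le\rho\le r$. By
\eqref{eq:blocks}, the variables $[x_{t_j}]_\rho$ together determine $p_{a,b}$. The
chain rule, run backwards in time, and \eqref{eq:bwd} give
\[
E(a,b)\le3d\rho+\tfrac13\sum_j\bigl(h(t_j,\rho)-h(t_j,\rho-\tau)\bigr).
\]
Integrate over $\rho\in[2\tau,r]$. The $j$th difference has integral at most
$\tau h(t_j,r)$. Now let $\tau\to0$.
\end{proof}

\section{Integrality of the entropy rate}\label{sec:int}

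Define
\[
\delta(t)=\sup_{0<a<b\le t}E(a,b)/(b-a).
\]
This function is nondecreasing and at most $d$. It is at least $1$, because the
$a$-interval of $s$ and $[y_a]_{b-a}$ together determine the $b$-interval of $s$.

\begin{prop}\label{prop:int}
Let $t_*\in(0,1]$ and $k=\lceil\delta(t_*)\rceil$. Then for all sufficiently small $R>0$,
\[
\int_0^Rh(t,\rho)\,d\rho\ge3kR^2/2,\qquad\forall t\in[t_*,1].
\]
\end{prop}

\begin{proof}
Put $\delta=\delta(t_*)$. Let $\theta>0$ be small in terms of $d$ and $\delta$, with
$1/\theta$ an even integer. By Lemma~\ref{lem:lower} there are $t$ and $r>0$ with
$3r<t<t_*-r$ and $h(t,r)\ge(3\delta-\theta)r$. We omit the subscript $t$ from
$v,A,B,y$. Put
\[
U=([v]_r,[x_t]_{\theta r}).
\]
Then $H(U)\le(\delta+3d\theta)r$, and \eqref{eq:two} gives
\begin{equation}\label{eq:AB}
H([A,B]_\rho\,|\,U)\ge2\delta\rho-O(\theta r),\qquad0\le\rho\le r.
\end{equation}

\emph{Step 1: projection to $\R^k$.} Let $\rho$ run over the multiples of $\theta r$ in
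$[0,r]$. Fix $s$, and consider the values of $[A]_\rho$ that occur together with
$[v(s)]_r$. By \eqref{eq:branch}, $\les2^{\delta i}$ of them are at distance comparable
to $2^i\ep^\rho$ from $A(s)$. A random orthogonal projection $\pi:\R^d\to\R^k$ sends
such a value to within $O(\ep^\rho)$ of $\pi A(s)$ with probability $O(2^{-ki})$.
Since $\delta\le k$, the expected total number of these coincidences is $\les1$.

By Fubini's theorem we can fix $\pi$ and shrink $\Omega$ so that
$([v]_r,[\pi A]_\rho)$ determines $[A]_\rho$. By Lemma~\ref{lem:rec} and
\eqref{eq:shear}, $([v]_r,[\pi A,\pi B]_\rho)$ then determines $[A,B]_\rho$ on a large
subset. So \eqref{eq:AB} holds for $(\pi A,\pi B)$ too.

Apply Lemma~\ref{lem:reg}(ii) to $U$, and let $\mu_U$ be the conditional law of
$(\pi A,\pi B)$ on $\Omega$. For $\ep^r\le\varrho\le1$ it gives mass at most
$\ep^{-O(\theta r)}\varrho^{2\delta}$ to each ball of radius $\varrho$ in $\R^{2k}$.
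By Plancherel's theorem,
\begin{equation}\label{eq:L2}
\int_{|\zeta|\le10Q}|\hat\mu_U(\zeta)|^2\,d\zeta\le\ep^{-O(\theta r)}Q^{2k-2\delta},
\qquad1\le Q\le\ep^{-r}.
\end{equation}

\emph{Step 2: smoothing by the shear.} Push the Lebesgue measure on
$\{\zeta\in\R^k:Q\le|\zeta|\le2Q\}\times[-1,1]$ forward by
$(\zeta,\lambda)\mapsto(\zeta,\lambda\zeta)$. The image gives mass $O(1/Q)$ to each unit
ball. As $\mu_U$ has bounded support, $|\hat\mu_U|^2$ is bounded by its convolution with
a fixed rapidly decreasing function. So its integral against this image measure is at
most $\ep^{-O(\theta r)}Q^{2k-2\delta-1}$, by \eqref{eq:L2}.

By Lemma~\ref{lem:rec} and Markov's inequality, we can therefore choose $\lambda$ such
that $\Omega_\lambda$ is large and the conditional law $\nu_U$ of
$Y=\pi A+\lambda\pi B$ on $\Omega$ satisfies
\begin{equation}\label{eq:annulus}
\mathbb E_U\int_{Q\le|\zeta|\le2Q}|\hat\nu_U(\zeta)|^2\,d\zeta
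\le\ep^{-O(\theta r)}Q^{2k-2\delta-1}
\end{equation}
for all dyadic $Q\in[1,\ep^{-r}]$. By \eqref{eq:shear} and Step~1, $(U,[Y]_\rho)$ has on
$\Omega_\lambda$ the same entropy as $(U,[y]_\rho)$. Let $\Omega'\subset\Omega_\lambda$ be
given by Lemma~\ref{lem:reg} for $U$, $(U,[Y]_{r/2})$ and $(U,[Y]_r)$. Let $D_U$ be the
$\ep^r$-neighbourhood of the set of values of $Y$ on $\Omega'$ that occur with a given
$U$.

Choose a Schwartz probability density on $\R^k$ which is positive on the closed unit
ball and has Fourier support in the unit ball. Rescale it to width $\ep^r$, and let
$F_U$ be its convolution with $\nu_U$. Then
\begin{equation}\label{eq:mass}
\mathbb E_U\int_{D_U}F_U\ges1,\qquad|D_U|\les\ep^{(k-\delta)r}.
\end{equation}
The Cauchy--Schwarz inequality and \eqref{eq:annulus} give
\[
k-\delta\le\max\{0,\,2(k-\delta)-1\}+O(\theta).
\]
Since $0\le k-\delta<1$ and $\theta$ is small, this forces $\delta=k$.

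Now write $H([y]_r\,|\,U,[y]_{r/2})=kr/2-c$, where $c\ge0$. Then $D_U$ has density
$\les\ep^c$ in every ball of radius $\ep^{r/2}$. Split $F_U$ by a smooth frequency cutoff
at $\ep^{-r/2}$. The low part is the convolution of a probability measure with a
Schwartz kernel of width $\ep^{r/2}$, so it contributes $O^*(\ep^c)$ to the integral in
\eqref{eq:mass}. The high part contributes at most $\ep^{r/4-O(\theta r)}$, by
\eqref{eq:annulus}. Hence $c=0$. No subrange of scales can contribute more than $k$
times its length, by \eqref{eq:branch}. Therefore
\begin{equation}\label{eq:exact}
H([y]_{\rho'+\tau}\,|\,U,[y]_{\rho'})=k\tau\qquad(r/2\le\rho'\le\rho'+\tau\le r).
\end{equation}

\emph{Step 3: from the forward endpoint to the frame.} Let $t'\in[t+r/2,t+3r/4]$ and
$2\tau\le\rho\le\theta r$, and put $\rho'=t'-t+\rho$. Under $\hat a_{t'-t}$, errors in $v$
and $A$ grow by a factor $O(\ep^{t-t'})$ at most, and errors in $B$ do not grow. So
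$(U,[y]_{\rho'})$ determines $[x_{t'}]_\rho$. Together with $[x_{t'+\tau}]_\rho$ it
determines $[y]_{\rho'+\tau}$, by \eqref{eq:blocks}. Thus \eqref{eq:exact} gives
\[
H([x_{t'+\tau}]_\rho\,|\,[x_{t'}]_\rho)\ge k\tau.
\]
Combining this with \eqref{eq:bwd}, we find that $\Delta(t',\rho)=3k\rho-h(t',\rho)$ satisfies
\[
\Delta(t'+\tau,\rho)\le\tfrac23\Delta(t',\rho)+\tfrac13\Delta(t',\rho-\tau).
\]
Iterate this $r/(4\tau)$ times, starting at time $t+3r/4$. The second argument performs
a random walk, which we stop when it falls below $2\tau$; there $\Delta\le6k\tau$. The
total drift is $r/12>\theta r$, so the walk stops with probability tending to $1$ as
$\tau\to0$. Hence $h(t+3r/4,\rho)\ge3k\rho$ for all $\rho\le\theta r$. The monotonicity in
Proposition~\ref{prop:mono} completes the proof.
\end{proof}

\section{Accumulation of the curve near a sphere}\label{sec:spheres}

Let $k=\min_t\lceil\delta(t)\rceil$, and choose $t_1\le1/2$ such that
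$\lceil\delta(t)\rceil=k$ on $(0,t_1]$.

\begin{prop}\label{prop:full}
We have $k=d$.
\end{prop}

Suppose that $k<d$. Fix $0<a<b<t_1$ with $a<\beta b$. In case (I) we also require
$b<Ka$, which is possible because $\beta K>1$. We shall find a $k$-sphere $S$ such that
\begin{equation}\label{eq:goal}
\dist(y_a(s),S)\les\ep^{b-a}\quad\text{on a large subset of }\Omega.
\end{equation}
This is a contradiction. Indeed, that subset meets some $a$-interval in measure
$\ges\ep^a$. There $p_a$ is constant and $\dist(\phi(s),p_aS)\les\ep^b$. So
\eqref{eq:hyp} gives $\ep^a\les\ep^{\beta b}$, whereas $a<\beta b$.

Apply Proposition~\ref{prop:int} with $t_*=a/2$, and compare with \eqref{eq:upper}. We
get $R>0$ with $10R<\min\{a,t_1-b\}$ such that
\begin{equation}\label{eq:plateau}
h(t,\rho)=3k\rho,\qquad H([y_t]_\rho)=H([v_t]_\rho)=k\rho
\end{equation}
for $\rho\le R$ and $a-R\le t\le b+R$.

\subsection{Construction of the spheres}
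In the next two lemmas $a\le t\le b+R$ and $0<m\le R/2$. We first apply
Lemma~\ref{lem:reg}(ii) to $[y_t]_m$, to $([y_t]_m,[v_t]_m)$ and to the $t$-interval of
$s$. In particular, for each $s\in\Omega$ the set of $\lambda$ with $s\in\Omega_\lambda$
is large.

\begin{lem}\label{lem:grid}
There are a large set $\Omega'\subset\Omega$ and vectors $v_j,B_{ji}$ $(j=1,2;\ 1\le i\le k)$
with
\[
|v_1-v_2|\ges1,\qquad|B_{j1}\wedge\dots\wedge B_{jk}|\ges1,
\]
such that for all $s\in\Omega'$, $j$ and $i$, some $s'\in\Omega$ satisfies
\begin{equation}\label{eq:witness}
(y_t,v_t,B_t)(s')=(y_t(s),v_j,B_{ji})+O(\ep^m).
\end{equation}
\end{lem}

\begin{proof}
In this proof write $y,v,B$ for $[y_t]_m,[v_t]_m,[B_t]_m$. An error of size $\ep^m$ at
time $t-m$ becomes, at time $t$, an error of size $O(\ep^m)$ followed by right
multiplication by a translation. The latter changes neither $v_t$ nor $B_t$. So
$[x_{t-m}]_m$ determines $(v,B)$. By \eqref{eq:fwd} with $\tau=r=m$, and
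\eqref{eq:plateau},
\[
H(y\,|\,v,B)\ge H([x_t]_m\,|\,[x_{t-m}]_m)\ge km.
\]
By \eqref{eq:two} and \eqref{eq:plateau}, $H(v,[B_t]_\rho)\ge km+k\rho$ for $\rho\le m$.
Therefore
\begin{equation}\label{eq:frost}
H([v_t]_\rho\,|\,y)\ge k\rho,\qquad H([B_t]_\rho\,|\,y,v)\ge k\rho,\qquad H(B\,|\,v)\le km.
\end{equation}

Sample $y$. Then sample $v_1,v_2$ independently from the law of $v$ given $y$. Finally
sample the $B_{ji}$ independently from the law of $B$ given $y$ and $v=v_j$. The whole
sample has entropy at least $(3+2k)km$, while $(v_j,B_{ji})_{j,i}$ has entropy at most
$(2+2k)km$. So $y$ has conditional entropy $km$, the largest possible, given
$(v_j,B_{ji})_{j,i}$.

Fix $\rho>0$. By \eqref{eq:frost} and regularity, each conditional law used above gives
mass $\les\ep^{k\rho}$ to any ball of radius $\ep^\rho$. So it gives mass $\les\ep^\rho$
to the $\ep^\rho$-neighbourhood of any affine subspace of dimension less than $k$.
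Letting $\rho\to0$ slowly, we see that the two required lower bounds hold with
probability $1-o(1)$. Hence some tuple satisfying them is compatible with
$\ges\ep^{-km}$ values of $y$. Let $\Omega'$ be the union of the corresponding level sets.
\end{proof}

\begin{lem}\label{lem:sphere}
There is a $k$-sphere $S$ such that $\dist(y_t,S)\les\ep^m$ on a large subset of $\Omega$.
\end{lem}

\begin{proof}
Apply $u^-(-v_1)$, followed by a linear map sending each $B_{1i}$ to $e_i$, which is
moderate and has a moderate inverse. Let $\mathcal L$ and $\mathcal L'$ be the sets of grid cubes of side
$\ep^m$ that meet the images of $y_t(\Omega)$ and $y_t(\Omega')$. Both have
$\approx\ep^{-km}$ elements.

Let $i\le k$. By \eqref{eq:witness} and \eqref{eq:shear}, the line in direction $e_i$
through any cube of $\mathcal L'$ passes within $O^*(\ep^m)$ of $\ges\ep^{-m}$ cubes of
$\mathcal L$. So the projection of $\mathcal L'$ along $e_i$ has $\les\ep^{-(k-1)m}$
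elements.

Let $(X_1,\dots,X_d)$ be uniform in $\mathcal L'$. Then $H(X_i\,|\,(X_j)_{j\ne i})\ge m$
for $i\le k$. By the chain rule $H(X_1,\dots,X_k\,|\,X_{k+1},\dots,X_d)\ge km$, and so
$H(X_{k+1},\dots,X_d)=0$. Thus a single $k$-plane meets $\ges\ep^{-km}$ cubes of
$\mathcal L'$. Its preimage is the required sphere.
\end{proof}

\subsection{Arbitrary discrete groups}
We need an elementary fact about interpolation.

\begin{lem}\label{lem:interp}
Let $D\subset\R^k$ be a large set of points of moderate norm, and let $F$ be a function
on a set containing $D$. Suppose that for each $\alpha\in D$ and $i\le k$ there is a
polynomial $P$ of degree at most $N$ such that
$F(\alpha+\lambda e_i)=P(\lambda)+O^*(\ep^r)$ for $\lambda=0$ and for a large set of
$\lambda\in[-1,1]$, uniformly in $\alpha$. Then on a large subset of $D$, $F$ agrees up to
$O^*(\ep^r)$ with a polynomial of degree at most $kN$.
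\end{lem}

\begin{proof}
Fix $i$, and let $\alpha[c]$ be $\alpha$ with its $i$th coordinate replaced by $c$. By
Fubini's theorem there are nodes $c_0,\dots,c_N$, at mutual distances $\ges1$, such that
for a large set of $\alpha\in D$ the approximation attached to $\alpha$ is valid at all
the $\alpha[c_l]$. For these $\alpha$,
\begin{equation}\label{eq:lagr}
F(\alpha)=\sum_lL_l(\alpha_i)F(\alpha[c_l])+O^*(\ep^r),
\end{equation}
where the $L_l$ are the Lagrange polynomials. Doing this for each $i$, we shrink $D$ so
that on every line parallel to an axis, $F|_D$ is within $O^*(\ep^r)$ of a single
polynomial of degree at most $N$.

Suppose inductively that on a large set $D'\subset D$, $F$ is within $O^*(\ep^r)$ of a
function that is polynomial in $\alpha_1,\dots,\alpha_{i-1}$. By H\"older's inequality
there are new separated nodes such that $\alpha$ and all the $\alpha[c_l]$ lie in $D'$
for a large set of $\alpha$. On this set \eqref{eq:lagr} holds with the new nodes, and it
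gives polynomiality in $\alpha_1,\dots,\alpha_i$.
\end{proof}

\begin{prop}\label{prop:improve}
Let $a\le t\le b$, $0<r\le R/6$ and $3r\le w\le(K-1)t-r$. Suppose that on $\Omega$ the
points $y_t$ and $y_{t+r}$ are within $O^*(\ep^w)$ of $k$-spheres $S$ and $S'$
respectively. Then on a large subset of $\Omega$, $y_t$ is within $O^*(\ep^{w+r})$ of a
$k$-sphere.
\end{prop}

\begin{proof}
\emph{Step 1: the displacement from $S$ is a function of the position.}
By \eqref{eq:plateau}, $y_t(\Omega)$ has diameter $\ges1$. So after shrinking $\Omega$,
some $z_0\in S$ with $|z_0|\le4$ is at distance $\ges1$ from $y_t(\Omega)$. Let $J_0$ be
the inversion at $z_0$, followed by an isometry, chosen so that $J_0$ is moderate and
maps $S$ to $\R^k\cup\{\infty\}$. Write
\[
J_0y_t=(\alpha_0,\ep^wF_0)\in\R^k\times\R^{d-k}.
\]
Then $F_0$ is moderate.

Fix a value $p$ of $p_{t,t+r}$. Then $y_t=py_{t+r}$ lies in a ball of radius $O(\ep^r)$,
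and is within $O^*(\ep^{w+r})$ of $pS'$. So $(\ep^{-r}\alpha_0,F_0)$ lies in a ball of
moderate radius, and is within $O^*(\ep^r)$ of an affine image of a $k$-sphere. Such an
image bounds a convex set in a $(k+1)$-plane, so its part in that ball is covered by
$\les\ep^{-kr}$ balls of radius $\ep^r$. Thus
\[
H([y_t]_{2r},[F_0]_r)\le2kr=H([y_t]_{2r}).
\]
We may therefore shrink $\Omega$ so that $[F_0]_r$ depends only on the grid cube of side
$\ep^{2r}$ containing $y_t$, and so that no two of the cubes that occur are adjacent. Then
\begin{equation}\label{eq:single}
|y_t(s)-y_t(s')|<\ep^{2r}\ \Longrightarrow\ |F_0(s)-F_0(s')|\les\ep^r .
\end{equation}

\emph{Step 2: two affine charts.}
Apply Lemma~\ref{lem:grid} with $m=3r$, and put $z_j=J_0\iota(v_j)$. The points $z_1,z_2$
have moderate norm, and are at distance $\ges1$ from each other and from $J_0y_t(\Omega)$.
For $s'$ as in \eqref{eq:witness},
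\[
J_0\xi_t(s')(\lambda e_1)=P(\lambda)\big/|\lambda e_1-\xi_t(s')^{-1}z_0|^2,
\]
where $P$ is a quadratic polynomial with leading coefficient $z_j+O^*(\ep^m)$. By
\eqref{eq:tangent}, the component of $P$ in $\R^{d-k}$ is $O^*(\ep^m)$ for a large set of
$\lambda$. By the Remez inequality, $z_j$ is within $O^*(\ep^m)$ of $\R^k$. Replace $z_j$
by its projection to $\R^k$, and put
\[
J_1y=\iota(J_0y-z_1)-\iota(z_2-z_1),\qquad J_2=\iota J_1,\qquad
J_jy_t=(\alpha_j,\ep^wF_j).
\]
Both $J_j$ are moderate and map $S$ to $\R^k\cup\{\infty\}$. Each $F_j$ is $F_0$ times a
function of $y_t$ of moderate size and moderate Lipschitz constant. So $F_j$ also
satisfies \eqref{eq:single}. We may thus regard $F_j$ as a function on the
$\ep^{5r/2}$-neighbourhood of $\alpha_j(\Omega)$ in $\R^k$, defined up to $O^*(\ep^r)$.
We have $|\alpha_1|\approx1$, and within $O^*(\ep^m)$ of $\alpha_1(\Omega)$,
\begin{equation}\label{eq:trans}
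F_1(\alpha)=|\alpha|^2F_2(\iota\alpha)+O^*(\ep^r).
\end{equation}

\emph{Step 3: the displacement is polynomial in each chart.}
Let $s'$ be as in \eqref{eq:witness}. The moderate maps $J_ju^-(v_j)$ and $J_j\xi_t(s')$
fix $\infty$ up to $O^*(\ep^m)$ in the spherical metric. So each has the form
$\Sigma u^-(v)$, with $\Sigma$ a moderate similarity and $|v|\les\ep^m$. Recall that
\[
u^-(v)(y)=\frac{y+|y|^2v}{1+2\langle v,y\rangle+|v|^2|y|^2}.
\]
Let $\lambda$ range over the large set for which $s'\in\Omega_\lambda$. From the form of
the first map and \eqref{eq:shear},
\[
\alpha_j(s'+\lambda\ep^t)=\alpha_j(s')+\lambda e_{ji}+O^*(\ep^m).
\]
Here $e_{ji}$ is the projection to $\R^k$ of the image of $B_{ji}$ under the linear part
of $\Sigma$. The discarded component is $O^*(\ep^m)$, because $J_jy_t$ stays that close to
$\R^k$. So $e_{j1},\dots,e_{jk}$ is a basis of $\R^k$ which has moderate distortion and is
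independent of $s'$.

Put $c(\lambda)=\omega_t(s')^{-1}\phi(s'+\lambda\ep^t)$. From the form of the second map,
\[
J_jy_t(s'+\lambda\ep^t)=(1+O^*(\ep^m))\,Q(c(\lambda)),
\]
where the first factor is a scalar and $Q$ is a quadratic map with moderate coefficients.
By Taylor's formula, $c$ is within $O^*(\ep^{(K-1)t})$ of a polynomial of degree at most
$K$. Since $(K-1)t\ge w+r$ and $F_j$ is moderate, $F_j(s'+\lambda\ep^t)$ is within
$O^*(\ep^r)$ of a polynomial in $\lambda$ of degree at most $2K$.

The $\ep^m$-neighbourhood of $\alpha_1(\Omega')$ is a large subset of $\R^k$. Apply
Lemma~\ref{lem:interp} to $F_1$ on this set, in the basis $(e_{1i})$. Then apply it to
$F_2$, in the basis $(e_{2i})$, on the image under $\iota$ of the resulting subset. We
obtain a large set $D$ and polynomials $P_1,P_2$, of degree at most some $N=O(1)$, such
that $F_1-P_1$ is $O^*(\ep^r)$ on $D$ and $F_2-P_2$ is $O^*(\ep^r)$ on $\iota D$.

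\emph{Step 4: comparison of the charts.}
By \eqref{eq:trans} and the Remez inequality, the polynomial
\[
|\alpha|^{2N}\bigl(P_1(\alpha)-|\alpha|^2P_2(\iota\alpha)\bigr)
\]
has coefficients $O^*(\ep^r)$. It is the image of $(P_1,P_2)$ under a fixed linear map.
So after changing coefficients by $O^*(\ep^r)$, we have
$P_1(\alpha)=|\alpha|^2P_2(\iota\alpha)$ identically. The homogeneous part of $P_2$ of
degree $i$ contributes a term of degree $2-i$. Hence
\[
P_1(\alpha)=c_0+c_1\alpha+c_2|\alpha|^2,
\]
with moderate vectors $c_0,c_2$ and a moderate linear map $c_1$.

The set $D$ accounts for $\ges\ep^{-km}$ values of $[y_t]_m$, and so for a large subset of
$\Omega$. On that subset $J_1y_t=(\alpha,\alpha^\perp)$ satisfies
\[
\alpha^\perp=\ep^w\bigl(c_0+c_1\alpha+c_2(|\alpha|^2+|\alpha^\perp|^2)\bigr)+O^*(\ep^{w+r}).
\]
Without the error term, these $d-k$ equations define a $k$-sphere. Their gradients are
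nearly orthonormal at points of moderate norm. So $J_1y_t$ is within $O^*(\ep^{w+r})$ of
that sphere, and we apply $J_1^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:full} in case {\rm(I)}]
Choose $r\le R/6$ such that $(b-a)/r$ is an integer and $b+3r\le Ka$. We claim that for
$t=b,b-r,\dots,a$, after shrinking $\Omega$, the point $y_t$ is within
$O^*(\ep^{b-t+3r})$ of a $k$-sphere.

For $t=b$ this is Lemma~\ref{lem:sphere}. Assume the claim at time $t+r$.
Lemma~\ref{lem:sphere} gives a sphere at time $t$ with precision $\ep^{3r}$. Now apply
Proposition~\ref{prop:improve} successively with $w=3r,4r,\dots,b-t+2r$. This is allowed,
because $b-t+3r\le(K-1)t$. The claim follows, and at $t=a$ it gives \eqref{eq:goal}.
\end{proof}

\subsection{Lattices}
This subsection is needed only for Theorem~\ref{thm:C2}\,a). Here algebraic entries
take the place of smoothness, as in the closing lemmas of \cite{LM,LMW}.

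\begin{proof}[Proof of Proposition~\ref{prop:full} in case {\rm(II)}]
Regard boundary points as null lines in $\R^{n+1}$, so that a $k$-sphere spans a subspace
of dimension $k+2$. We measure distances in projective space, and form wedge products
with unit vectors.

Since $n\ge3$, there is a basis in which $\Gamma$ has entries in a number field; this is a
consequence of local rigidity, see \cite[Theorem~0.11]{GR}. The logarithmic height of
$\gamma\in\Gamma$ is $O(1+\dist(o,\gamma o))$. To see this, cut the geodesic from $o$ to
$\gamma o$ at its cusp excursions. This writes $\gamma$ as a product of factors $\gamma_i$
with $\sum(1+\log\|\gamma_i\|)=O(1+\dist(o,\gamma o))$. Each factor lies in a fixed finite
set or in one of finitely many unipotent cusp lattices. In such a lattice the entries are
fixed polynomials in integer coordinates.

By Proposition~\ref{prop:nondiv} the points $x_t$ are at depth $o(T)$ in the cusps, so we
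may take $o_t$ moderate. Let $m=R/2$. Let $\tau$ be small compared with $m$, with
$(b-a)/\tau$ an integer, and consider the times $t=a,a+\tau,\dots,b+\tau$. By
Lemma~\ref{lem:sphere}, we may assume that each $y_t$ is within $O^*(\ep^m)$ of a subspace
$W_t$ of dimension $k+2$. By Lemma~\ref{lem:reg}(ii), we may assume that each value of
$p_{t,t+\tau}$ is taken on a set of measure $\approx\ep^{k\tau}$.

The null lines within $\ep^{2\rho}$ of a subspace of dimension $k+1$ are covered by
$O(\ep^{-(k-1)\rho})$ balls of radius $\ep^\rho$. So by \eqref{eq:plateau}, for $\rho\le R$,
\begin{equation}\label{eq:GP}
|\{s\in\Omega:\dist(y_t,W)\le\ep^{2\rho}\}|\les\ep^\rho\qquad\text{if }\dim W\le k+1.
\end{equation}
Take $\rho=(k+1)\tau$. For each value $p$ of $p_{t,t+\tau}$ we find $k+2$ values of $y_t$,
occurring with $p$, whose wedge product has norm at least $\ep^{O(\tau)}$. They are within
$O^*(\ep^m)$ of both $W_t$ and $pW_{t+\tau}$. Hence
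\begin{equation}\label{eq:W}
\dist(pW_{t+\tau},W_t)\le\ep^{m-O(\tau)}.
\end{equation}

Choose $s_0,\dots,s_{k+2}\in\Omega$ at random. By \eqref{eq:plateau} and \eqref{eq:GP}, with
probability $1-o(1)$ the wedge product of $y_t(s_1),\dots,y_t(s_{k+2})$ has norm $\ges1$,
and for $i\ge1$,
\[
|y_t(s_i)-y_t(s_0)|\ges1,\qquad|v_{t+\tau}(s_i)-v_{t+\tau}(s_0)|\ges1.
\]
Put $g_i=p_{t,t+\tau}(s_i)\,p_{t,t+\tau}(s_0)^{-1}\in o_t^{-1}\Gamma o_t$. The matrices
$\ep^\tau\hat a_{\pm\tau}$ have rank one up to $O(\ep^\tau)$. So $\ep^{2\tau}g_i$ is within
$O(\ep^\tau)$ of a bounded matrix of rank one, with image $y_t(s_i)$ and with trace of
absolute value $\ges1$.

Thus $g_i$ has an eigenline $z_i$ within $O^*(\ep^\tau)$ of $y_t(s_i)$, and it contracts a
ball of radius $\ges1$ about $z_i$ by a factor $1/2$. This eigenline is null. By
\eqref{eq:W}, $g_i$ moves $W_t$ by at most $\ep^{m-O(\tau)}$. Applying $g_i$ to the point of
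$W_t$ nearest to $z_i$, we get
\[
\dist(z_i,W_t)\le\tfrac12\dist(z_i,W_t)+\ep^{m-O(\tau)}.
\]
Let $S_t$ be the $k$-sphere through $z_1,\dots,z_{k+2}$.

Let $t<b$, let $z'$ be one of the points defining $S_{t+\tau}$, and let $p$ be any value of
$p_{t,t+\tau}$. The $k+3$ lines $z_1,\dots,z_{k+2},pz'$ are within $\ep^{m-O(\tau)}$ of
$W_t$, so their wedge product has norm at most $\ep^{m-O(\tau)}$. Their images under $o_t$
are algebraic, of bounded degree and of logarithmic height $O(\tau T)$. If $\tau/m$ is small
in terms of $\Gamma$, Liouville's inequality forces the wedge product to vanish.

So $pS_{t+\tau}=S_t$, and therefore $p_{a,b}S_b=S_a$ on $\Omega$. The sphere $S_b$ meets the
ball $|y|\le4$. The image of this ball under $p_{a,b}$ contains $y_a$ and has diameter
$O(\ep^{b-a})$. This gives \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}
By Propositions~\ref{prop:mono}, \ref{prop:int} and \ref{prop:full}, there is $r\in(0,1/4)$
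such that
\begin{equation}\label{eq:fulldim}
h(t,r)=3dr,\qquad\text{where }t=1-r.
\end{equation}
For $s\in\Omega$ and $|\lambda|\le1$,
\[
u(\phi(s+\lambda\ep^t))a_T=\omega_t(s)w_\lambda\hat a_r\ell(s)^{-1}u(O^*(\ep^{2t-1})).
\]
We use the defining property of $\Omega$ for the dyadic interval containing $s$ whose length
lies in $(\ep^t/2,\ep^t]$. Its endpoints, in the parameter $\lambda$, and the similarity
$\ell(s)$ need only be known to a precision $\ges1$. So after shrinking $\Omega$, there are
a fixed interval $J\subset[-1,1]$ and a fixed moderate linear similarity $\ell$ such that
\[
\Phi(x)=\int_J\partial_jf(xw_\lambda\hat a_r\ell^{-1})\,d\lambda
\]
is at least $\eta/5$ at $\Gamma\omega_t(s)$ for every $s\in\Omega$.

The Lipschitz constant of $\Phi$ is $O^*(\ep^{-r})$, and it is moderate along $Z$. By
Proposition~\ref{prop:nondiv}, $\Phi\ge\eta/6$ on a set of measure $\ges\ep^{3dr}$ lying over
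the $\ep^r/3$-ball about each $x_t(s)$. By \eqref{eq:fulldim}, $\|\Phi\|_2\ges1$.

On the other hand, let $\varpi$ be the right regular representation on $L^2(\GG)$. Put
$f_1=\varpi(\ell^{-1})f$. Then $\varpi(\ell^{-1})\partial_jf=Yf_1$, where $Y\in\mathfrak g$ is
a moderate constant vector field. Choose a moderate infinitesimal linear similarity $Y'$
with $Y'e_1=Y$. Then $\Ad(w_\lambda^{-1})Y'=Y'+\lambda Y$, and so
\[
\lambda\langle\varpi(w_\lambda)Yf_1,Yf_1\rangle
=-\langle\varpi(w_\lambda)f_1,Y'Yf_1\rangle-\langle\varpi(w_\lambda)Y'f_1,Yf_1\rangle=O^*(1)
\]
for all $\lambda\in\R$. Since $w_\lambda\hat a_r=\hat a_rw_{\lambda\ep^{-r}}$,
\[
\|\Phi\|_2^2\les\int_J\int_J\min\{1,\ep^r/|\lambda-\lambda'|\}\,d\lambda\,d\lambda'\les\ep^r .
\]
This contradiction proves Theorem~\ref{thm:key}.\qed

\section{Deduction of the main results}

We return to ordinary units of time. Let $\kappa\le1$ be as in Theorem~\ref{thm:key}. Fix a
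smooth probability density $\chi$ supported in the unit ball of $\R^d$, and put
$\chi_j(w)=w_j\chi(w)$. For $0\le\tau\le t$ define
\begin{align*}
\cI_t(y)&=\int_If(\Gamma u(\phi(s)+y)a_t)\,ds,\\
\cI_{t,\tau}(y)&=\int\cI_t(y+e^{-\tau}w)\chi(w)\,dw,\\
f^\chi_t(x)&=\int f(xu(w)a_t)\chi(w)\,dw.
\end{align*}
Since $u(y)a_\tau u(w)a_{t-\tau}=u(y+e^{-\tau}w)a_t$, we have
\begin{align}
\partial_{y_j}\cI_{t,\tau}(y)&=e^\tau\int_I\partial_j(f^\chi_{t-\tau})
(\Gamma u(\phi(s)+y)a_\tau)\,ds,\label{eq:dy}\\
\partial_\tau\cI_{t,\tau}(y)&=-\sum_j\int_I\partial_j(f^{\chi_j}_{t-\tau})
(\Gamma u(\phi(s)+y)a_\tau)\,ds.\label{eq:dtau}
\end{align}
Let $f^*$ be the sum of the absolute values of the derivatives of $f$ of order at most two.
Then, uniformly in $t\ge0$,
\begin{equation}\label{eq:star}
(f^\chi_t)^*(x)\ll\int_{|w|\le1}f^*(xu(w)a_t)\,dw,
\end{equation}
and likewise for $\chi_j$. Indeed, for $X\in\mathfrak g$, split $\Ad(u(-w))X$ into its
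translation part and the rest. The first is removed by integration by parts in $w$, and the
second stays bounded under $\Ad(a_{-t})$. In particular $\|f_t^\chi\|$ and
$\|f_t^{\chi_j}\|$ are $O(\|f\|)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We omit factors $L^{O(1)}\|f\|$. Theorem~\ref{thm:key}, applied to the translates of $\phi$,
gives $|\nabla\cI_t|\ll e^{(1-\kappa)t}$. This settles the case $|y|\le e^{-t}$, and shows
that $|\cI_t-\cI_{t,t}|\ll e^{-\kappa t}$. Applying Theorem~\ref{thm:key} to \eqref{eq:dy} and
\eqref{eq:dtau}, we get
\begin{equation}\label{eq:tube}
|\nabla\cI_{t,\tau}|\ll e^{(1-\kappa)\tau},\qquad|\cI_t-\cI_{t,\tau}|\ll e^{-\kappa\tau}.
\end{equation}
For $|y|>e^{-t}$ take $\tau=\log(1/|y|)$.
\end{proof}

The estimates \eqref{eq:tube} hold in case (II) as well. Now let $\psi$ be as in the
introduction. Choose the point $\infty$ off the curve $\sigma$, and let $\phi$ be $\sigma$ in
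the resulting coordinates. The lift of $\psi$ is $u(\phi(s))a_{b(s)}u^-(v(s))\SO(d)$, with $b$
and $v$ Lipschitz. Divide $I$ into intervals $J$ of length $\vartheta$, and pick $s_J\in J$.
For $s\in J$,
\begin{equation}\label{eq:psi}
\dist\bigl(g_t\psi(s),\ \Gamma u(\phi(s))a_{t+b(s_J)}\SO(d)\bigr)\ll\vartheta+e^{-t}.
\end{equation}
After reparametrization by $I$, each $\phi|_J$ satisfies the hypotheses of
Theorem~\ref{thm:key} with $L=O(1/\vartheta)$. We are in case (I) if $\sigma$ is
$l$-nondegenerate, and in case (II) under the assumptions of Theorem~\ref{thm:C2}\,a).

\begin{proof}[Proofs of Theorem~\ref{thm:rate} and Theorem~\ref{thm:C2}]
Put $\Lambda=\min\{1,\lambda_1(M)\}$. Correlations of smooth functions under the geodesic
flow decay like $e^{-c(n)\Lambda t}$, in terms of Sobolev norms whose order depends only on
$n$; see \cite[Theorem~1.1]{EO}. By the thickening argument of \cite[\S2.4]{KM}, there are
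$c_1,C_1>0$, depending only on $n$, such that
\[
\Bigl|\cI_{t,\tau}(0)-\int f\,d\mu\Bigr|\ll e^{C_1\tau-c_1\Lambda t}\|f\|_{\rm Lip}.
\]
Mollify $f$ at scale $\vartheta$, and use \eqref{eq:psi} and \eqref{eq:tube} on each $J$. The
left side of \eqref{eq:rate} is then at most a constant times
\[
\bigl(\vartheta+e^{-t}+\vartheta^{-C_2}e^{-\kappa\tau}+e^{C_1\tau-c_1\Lambda t}\bigr)\|f\|_{\rm Lip},
\]
where $C_2$ depends only on $\kappa$ and $n$. We may assume that $c_1\le1\le C_1$. Take
$\tau=c_1\Lambda t/(2C_1)$, and take $\vartheta$ comparable to $e^{-\kappa\tau/(C_2+1)}$. This
proves Theorem~\ref{thm:rate} and Theorem~\ref{thm:C2}\,a).

For b), put $t=\frac12\log(1/\varrho)$. If $\dist(\sigma(s),S)\le\varrho$, the base point of
$g_t\psi(s)$ is within $O(\sqrt\varrho)$ of the compact hypersurface $M_1$. Apply
\eqref{eq:rate} to $f=\max\{0,1-\dist(\cdot,M_1)/\varrho^{\beta}\}$, where
$\beta=\min\{\kappa,1\}/4$. The measure of the set of such $s$ is
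$O(\varrho^\beta+\varrho^{\kappa/2-\beta})=O(\varrho^\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
Let $f$ be smooth with compact support. We first claim that the right side of
\eqref{eq:star} is $O((1+t)^{-q/2})$, uniformly in $x$.

Let $P_t$ be the operator on $L^2(M)$ of averaging over spheres of radius $t$. Let
$F\in C_c(M)$ be nonnegative and equal to $1$ on a sufficiently large compact set. Thickening
in the nonexpanding directions bounds the right side of \eqref{eq:star} by a constant times
$\langle P_tF,F\circ\gamma\rangle$, for a deck transformation $\gamma$ depending on $x$.

The operator $P_t$ is a function of the Laplacian, given by the spherical functions. These
are positive for eigenvalues in $[0,d^2/4]$. For larger eigenvalues they are bounded in
absolute value by some $\Xi(t)=O((1+t)e^{-dt/2})$. So $P_t+\Xi(t)$ is a positive operator
commuting with $\gamma$, and the Cauchy--Schwarz inequality gives
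\[
\langle P_tF,F\circ\gamma\rangle\le\langle P_tF,F\rangle+\Xi(t)\|F\|_2^2 .
\]
The claim now follows from \eqref{eq:OP}.

The points $\Gamma u(\phi(s))a_\tau$ lie in a ball of radius $\tau+O(1)$, whose volume is
$O((1+\tau)^q)$. Multiply $f^{\chi_j}_{t-\tau}$ by a smooth cutoff equal to $1$ near this
ball, and then apply Theorem~\ref{thm:key} to \eqref{eq:dtau}. We get
\[
|\partial_\tau\cI_{t,\tau}(0)|\ll e^{-\kappa\tau}(1+\tau)^{q/2}(1+t-\tau)^{-q/2}.
\]
Since $t\le(1+\tau)(1+t-\tau)$, it follows that
\[
t^{q/2}|\cI_t(0)-\cI_{t,\tau}(0)|\ll e^{-\kappa\tau/2},\qquad\forall t\ge\tau.
\]
For fixed $\tau$, $\cI_{t,\tau}(0)$ is the average of $f\circ g_t$ against a fixed smooth
probability density on an unstable horosphere. By \eqref{eq:OP} and thickening,
$t^{q/2}\cI_{t,\tau}(0)\to c_M\int f\,dx$. Letting $\tau\to\infty$, we conclude that
$t^{q/2}\cI_t(0)\to c_M\int f\,dx$. The same holds for the average over each subinterval $J$.

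Finally let $f\in C_c(T^1(M))$. Choose smooth compactly supported functions $f_\pm$, with
integrals close to that of $f$, such that $f_-(x')\le f(x)\le f_+(x')$ whenever $x$ and $x'$
are sufficiently close. Apply the result just proved to $f_\pm$ on each $J$, and use
\eqref{eq:psi} with $\vartheta$ small.
\end{proof}

\end{document}
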